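\documentclass[10pt]{iopart}
\def\g{{\bf g}}
\def\b{{\bf b}}
\def\s{{\bf s}}
\def\l{{\bf l}}
\def\ee{{\bf e}}
\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\QQ{{\bf Q}}
\def\bs{\backslash}
\def\hG{\hat\Gamma}
\def\qed{\vrule height8pt width6pt depth1pt}

\begin{document}

\title[Cohomology, amenability, and compactification]{Cohomology, amenability, and compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}

Torre has shown that an $m$-dimensional homogeneous space $G/K$ with an invariant volume form has no compact discrete quotient unless $H^m(\g,K)\neq 0$. Neither this condition nor its later refinements is sufficient. We give a necessary and sufficient condition when $K$ is amenable and $G$ lies in a class that includes all connected real algebraic groups: a compact quotient exists if and only if a connected subgroup of $G$ having a uniform lattice acts properly and cocompactly. This is the statement of Kobayashi's conjecture for these spaces. The subgroup can be taken to contain the non-compact part of a Levi factor of $G$. Unless $G$ has a simple factor of type $SO(1,d)$ or $SU(1,d)$, every compact quotient arises from such a subgroup, up to a finite cover.

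\end{abstract}

The question of which homogeneous geometries can be carried by a compact manifold arises in both cosmology and geometry. Among the Bianchi models, Ashtekar and Samuel ruled out class B \cite{AS}. Torre \cite{Torre} explained this in cohomological terms: if an $m$-dimensional space $G/K$ has an invariant volume form and a compact quotient, then $H^m(\g,K)\neq 0$. His argument, like the earlier ones of Kobayashi and Ono \cite{KO} and of Benoist and Labourie \cite{BL}, allows $K$ to be non-compact. Morita \cite{Morita} sharpened it by showing that the volume class must remain non-zero in the cohomology relative to a maximal compact subgroup of $K$. For reductive $G$ and $K$, Kassel, Morita and Tholozan \cite{KMT} have recently added an obstruction from homotopy theory. All of these conditions are only necessary.

A sufficient condition is that some connected subgroup with a uniform lattice act properly and cocompactly on $G/K$ \cite{Kob}. The resulting quotients are called standard. Kobayashi has conjectured that a space of reductive type has a standard quotient whenever it has a compact one (see \cite{KY,KMT}). Outside the reductive setting, the general results of this kind that we know of concern amenable $G$: solvable algebraic groups \cite{FG}, completely solvable groups (see \cite{Maeta}) and Cartan motion groups \cite{KY}. There is closely related work on plane waves \cite{KathO,HKMZ}. These proofs embed the discrete group itself, as a lattice, in a connected or nearly connected group. That cannot be done in general once $G$ has a non-compact semisimple part, because of deformations such as Goldman's \cite{Goldman}.

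In this note we prove the statement of the conjecture for amenable isotropy groups, with no restriction on the semisimple part of $G$. This covers all solvable isotropy groups, as well as the Euclidean groups that occur as isotropy in plane waves and in Galilean and Carrollian geometry. The main point is that Torre's class then factors, with the volume form of the semisimple quotient of $G$ as one factor. This forces the discrete group to project onto a uniform lattice. The other factor shows that a connected group, which need not contain the discrete group, is transverse to every conjugate of the isotropy. Goldman and Hirsch used a volume class in a similar way to prove transitivity of algebraic hulls of affine holonomy groups \cite{GH}.

First we fix terminology. A {\it compact quotient} of $M=G/K$ is a compact manifold $\Gamma\bs M$, where $\Gamma\subset G$ is discrete and acts freely and properly. A {\it uniform lattice} is a discrete cocompact subgroup. We call $K$ {\it amenable} if it has finitely many components and the Levi factor of its identity component $K^0$ is compact. Lie algebras are denoted by bold letters. The cohomology $H^*(\g)$ is that of the left-invariant forms on $G$ \cite{CE}, and these forms descend to $\Gamma\bs G$. Let $\bar S$ be the adjoint group of the sum of the non-compact simple factors of $\g/{\rm rad}\,\g$, and let $p\colon G\to\bar S$ be the natural map.

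For a subgroup $J\subset GL(n,\RR)$, let $\hat J$ be the identity component, in the usual topology, of the real points of its Zariski closure. We call such groups {\it algebraic}. A group is {\it triangular} if it is conjugate into the upper triangular matrices with positive diagonal. Connected triangular groups, and their quotients by connected subgroups, are contractible. Every algebraic group decomposes as
\begin{equation}
(SZ)\,U,\qquad Z=Z_c\times A.
\label{levi}
\end{equation}
Here $U$ is the unipotent radical and $S$ is any Levi subgroup. The group $Z$ is connected, abelian and commutes with $S$, with $Z_c$ a compact torus and $A$ triangular. The radical is $R=ZU$, commutators with elements of $R$ lie in $U$, and $AU$ is normal and triangular. The torus $Z_c$ is a maximal compact subgroup of $R$ and contains the finite group $S\cap R$.

A connected group $J$ contains the commutator subgroup of $\hat J$. We call a closed connected subgroup $G\subset GL(n,\RR)$ {\it admissible} if the abelian group $\hat G/G$ is a vector group. Algebraic groups are admissible, and so are closed connected linear groups with triangular radical. The map $p$ extends to $\hat G$. We use admissibility only through the following observation.

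\medskip\noindent
($*$) {\it If $J\subset\hat G$ is closed and connected, then $J/(G\cap J)$ is a vector group. Hence $G\cap J$ is connected, its inclusion in $J$ is a homotopy equivalence, and $J\subset G$ whenever $J$ is semisimple or $G\cap J$ is cocompact in $J$.}

\medskip\noindent
Indeed, $J/(G\cap J)$ is a connected Lie group that injects into $\hat G/G$. In particular, $G$ contains every compact subgroup of $\hat G$.

We can now state the result.

\bigskip
\noindent
{\bf Theorem.}
{\it Let $G$ be admissible, let $K\subset G$ be closed and amenable, and suppose that $M=G/K$ has a $G$-invariant volume form. Then $M$ has a compact quotient if and only if there is a closed connected subgroup $L\subset G$ such that

\smallskip
(a) $L$ acts properly and cocompactly on $M$, and

(b) $L$ contains a uniform lattice.

\smallskip\noindent
More precisely, if $\Gamma\bs M$ is a compact quotient, then:

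\smallskip
(i) $p(\Gamma)$ is a uniform lattice in $\bar S$, and $\Gamma\cap\ker p$ is virtually polycyclic;

(ii) some $L$ satisfying (a) and (b) contains all the non-compact simple factors of a Levi subgroup of $G$;

(iii) if no simple factor of $\bar S$ is locally isomorphic to $SO(1,d)$ or $SU(1,d)$, this $L$ can be chosen to contain a subgroup of finite index in $\Gamma$.}

\bigskip\noindent
{\bf Proof:}

Suppose (a) and (b) hold. By Selberg's lemma, $L$ has a torsion-free uniform lattice, and this gives a compact quotient.

Conversely, let $\Gamma\bs M$ be compact. Then $\Gamma$ is finitely generated. None of (i)--(iii) is affected by passing to a subgroup of finite index. So we may assume that $\Gamma$ is torsion-free and is contained, and Zariski dense, in $\hG$.

\medskip\noindent
{\sl Step 1: removing the compact directions.}
Since $K$ is amenable, (\ref{levi}) gives $\hat K=CT_K$, with $C$ compact and connected and $T_K$ normal and triangular. By ($*$), $K_1=CK^0$ is a closed connected subgroup of $G$. Put $B=K_1\cap T_K$. Then $K_1$ is the semidirect product of $C$ and $B$, so $B$ is connected and triangular. The projections
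\begin{equation}
G/K\longleftarrow G/K^0\longrightarrow G/K_1\longleftarrow G/B
\end{equation}
are proper. A closed subgroup of $G$ therefore acts properly and cocompactly on one of these spaces if and only if it does so on all of them.

The determinant of $K_1$ acting on $\g/{\bf k}_1$ restricts, on the normal subgroups $K^0$ and $B$, to their determinants on $\g/{\bf k}$ and $\g/\b$. It is trivial on $K^0$ by hypothesis and on $C$ by compactness. So it is trivial on $B$, and $G/B$ has an invariant volume form.

Let $T$ be the subgroup $AU$ of $\hat G$. Let $P$ be the product of $T$ with the non-compact simple factors of a Levi subgroup of $\hat G$. Then $P$ is a normal algebraic subgroup, and $\hat G/P$ is compact. Algebraic homomorphisms preserve positivity of eigenvalues, so $P$ contains every connected triangular subgroup of $\hat G$. Put
\begin{equation}
G_1=G\cap P\hG,\qquad G_2=G\cap\hG .
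\end{equation}
These groups are connected by ($*$), and $\Gamma\subset G_2\subset G_1$. Since $G$ contains a maximal compact subgroup of $\hat G$, it maps onto $\hat G/P$. Hence $G_1\bs G$ is compact.

Every conjugate $B_g=gBg^{-1}$, $g\in G$, lies in $G\cap P$, which is normal in $G$ and contained in $G_1$. So there is a submersion
\begin{equation}
G/B\longrightarrow G_1\bs G,\qquad gB\mapsto G_1g,
\label{sub}
\end{equation}
whose fibres are the $G_1$-orbits $G_1/B_g$. As $B_g$ acts trivially on $\g/\g_1$, each fibre has a $G_1$-invariant volume form. The group $\Gamma$ acts freely, properly and cocompactly on each fibre.

Fix $g$, and let $m'=\dim G_1/B_g$. Let $\nu$ be the pull-back to $G_1$ of the invariant volume form of $G_1/B_g$. It is a closed left-invariant form, equal to the exterior product of a basis of the annihilator of $\b_g$. The space $\Gamma\bs G_1$ is a bundle, with contractible fibre $B_g$, over the closed oriented $m'$-manifold $\Gamma\bs G_1/B_g$. As in \cite{Torre,Morita}, it follows that
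\begin{equation}
\hbox{$\nu$ is not exact on $\Gamma\bs G_1$.}
\label{nonexact}
\end{equation}
Moreover, $m'$ is the highest degree in which $H^*(\Gamma\bs G_1;\ZZ_2)$ is non-zero.

\medskip\noindent
{\sl Step 2: the volume class factors.}
Let $\s=\g_1/{\rm rad}\,\g_1$. Let $I\approx H^*(\s)$ be the algebra of $\s$-invariant exterior forms on $\s$, regarded by pull-back as closed forms on $\g_1$. Let $\sigma\in I$ be non-zero and of top degree.

We claim that each $x\in I$ of positive degree vanishes on every solvable subalgebra of $\s$. After complexifying, it suffices to consider a Borel subalgebra ${\bf t}+{\bf n}$. Evaluate $x$ on weight vectors. By invariance under ${\bf t}$, the result is zero unless the weights add up to zero, that is, unless all the arguments lie in ${\bf t}$. The restriction of $x$ to ${\bf t}$ is invariant under the Weyl group. Invariance under the reflection in a root forces its contraction with the corresponding coroot to vanish. The coroots span ${\bf t}$, which proves the claim.

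Thus $x$ vanishes on $\b_g$. It lies in the ideal generated by the annihilator of $\b_g$, and so $x\wedge\nu=0$.

By the theorem of Hochschild and Serre \cite[Theorem 13]{HS}, $H^*(\g_1)$ is the tensor product of $I$ with the invariant part of the cohomology of the radical. In particular it is a free $I$-module. By Poincar\'e duality, the only elements of $I$ that are annihilated by all elements of positive degree are the multiples of $\sigma$. Consequently
\begin{equation}
\nu=\sigma\wedge\tau+d\beta,
\label{factor}
\end{equation}
where $\tau$ and $\beta$ are left-invariant forms on $G_1$ and $d\tau=0$.

\medskip\noindent
{\sl Step 3: $\hG$ maps onto $\bar S$.}
Let $\mu$ be a Haar form on $\bar S$. The algebra $\s$ is the direct sum of the Lie algebra of $\bar S$ and a compact ideal, so $\sigma$ is the product of $p^*\mu$ with a closed form. By (\ref{nonexact}) and (\ref{factor}), $p^*\mu$ is not exact on $\Gamma\bs G_1$.

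The group $Q=p(\hG)$ is closed and connected, being the image of an algebraic group. Suppose that $Q\neq\bar S$. We shall find a vector field $Y$ on $\bar S$ that has divergence $1$ and is invariant under left translation by $Q$. Then $p^*(Y\cdot\mu)$ is a $\Gamma$-invariant primitive of $p^*\mu$, which is a contradiction.

In a local trivialization $Q\times O$ of the principal bundle $\bar S\to Q\bs\bar S$, the form $\mu$ is the product of a left Haar form on $Q$ and a volume form on $O$. A left-invariant field $X$ on $Q$ has the constant divergence $-{\rm tr}\,{\rm ad}_{\bf q}X$.

If $Q$ is not unimodular, choose $X$ with divergence $1$ in each trivialization. Patching these vertical fields with a partition of unity on the base gives $Y$.

If $Q$ is unimodular, the local volume forms on $O$ define an $\bar S$-invariant volume form on $Q\bs\bar S$. This space is not compact. Otherwise the Borel density theorem \cite[Chapter V]{Rag} would make ${\bf q}$ an ideal, and $\bar S$ has no proper cocompact connected normal subgroup. So the volume form is exact, and $Q\bs\bar S$ has a vector field of divergence $1$. Let $Y$ be its horizontal lift for a principal connection. In each trivialization the vertical part of $Y$ is left-invariant on every fibre, hence divergence-free. So ${\rm div}\,Y=1$.

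\medskip\noindent
{\sl Step 4: the projection of $\Gamma$.}
From now on $S$, $Z$, $U$ and $R$ refer to a decomposition (\ref{levi}) of $\hG$. The non-compact simple factors of $S$ map trivially to $\hat G/P$, and by Step 3 they map onto $\bar S$. Hence they map onto $P/T$, and $P\hG=T\hG$.

A Zariski closed group that contains a matrix with positive eigenvalues contains the one-parameter group through that matrix. So $T\cap\hG$ is connected, and $P\hG/\hG\approx T/(T\cap\hG)$ is contractible. By ($*$), the inclusion $G_2\to G_1$ is a homotopy equivalence. The same is then true of $\Gamma\bs G_2\to\Gamma\bs G_1$, which is the inclusion of a fibre of a bundle over the contractible space $G_2\bs G_1$. Therefore
\begin{equation}
\hbox{$\sigma\wedge\tau$ is not exact on $\Gamma\bs G_2$.}
\label{nonexact2}
\end{equation}
Since $T$ is solvable, $S$ is also a Levi subgroup of $G_1$. So the restriction of $\sigma$ to $G_2$ is the pull-back of a Haar form on $\hG/R$.

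Let $\Delta=\Gamma\cap R$, and let $\Gamma_0\approx\Gamma/\Delta$ be the image of $\Gamma$ in $\hG/R$. Auslander's theorem \cite[Theorem 8.24]{Rag} says that, for a discrete subgroup of a Lie group, the closure of its image modulo a closed connected solvable normal subgroup has solvable identity component. In our case the Lie algebra of that component is normalized by $\Gamma$, and hence by $\hG$. It is thus a solvable ideal of a semisimple algebra, so it vanishes. This shows that $\Gamma_0$ is discrete.

If the connected manifold $\Gamma_0\bs(\hG/R)$ were not compact, its volume form would be exact, contrary to (\ref{nonexact2}). So $\Gamma_0$ is a uniform lattice. The map $\hG/R\to\bar S$ is onto with compact kernel, and $\Delta$ is polycyclic, being a discrete solvable linear group. This proves (i).

\medskip\noindent
{\sl Step 5: the group $L$.}
We first enclose $\Delta$ in a connected group, by a variant of the syndetic hull of \cite{FG}. Let $\Lambda=\Gamma\cap U$, and let $N$ be its Zariski closure. By Malcev's theory \cite[Chapter II]{Rag}, $N$ is connected and $\Lambda$ is a uniform lattice in it. Zariski density of $\Gamma$ shows that $N$ is normal in $\hG$. Since $[\Gamma,\Delta]\subset\Lambda$, it also shows that $\Delta$ lies in
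\begin{equation}
D=\{r\in R\ |\ [\hG,r]\subset N\}.
\end{equation}
The group $D$ is cut out of $R$ by polynomial equations, so it has finitely many components. The quotient $D/N$ is central in $\hG/N$. Write it as $D_c\times V_0$, with $D_c$ compact and $V_0$ a vector group. Being compact and central, $D_c$ lies in every maximal compact subgroup of $R/N$, and in particular in the image of $Z_c$.

Let $V_1\subset V_0$ be the span of the projection of $\Delta$ to $V_0$, and let $F\subset D$ be the inverse image of $V_1$. Then $F$ is closed, connected and normal in $\hG$. Put
\begin{equation}
E=Z_cF,\qquad L=SE.
\end{equation}
We have $\Delta\subset E$ and $E/N\approx Z_c\times V_1$. The projection of $\Delta$ spans $V_1$, and $\Lambda$ is cocompact in $N$. So $\Delta$ is a uniform lattice in $E$.

The group $S$ normalizes $E$, and $S\to\hG/R$ is a finite covering with kernel in $Z_c$. Hence $L$ is a closed connected subgroup, with $L\cap R=E$ and $L/E=\hG/R$. By ($*$), both $S$ and $E$ lie in $G$, so $L\subset G_2$. The group $E$ is unimodular because it has a lattice, and it follows that $L$ is unimodular.

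Since $E$ is connected and contains $Z_c$, the space $\hG/L\approx R/E$ is contractible. By ($*$) and Step 4, the inclusions $E\to G\cap R$ and $L\to G_2\to G_1$ are homotopy equivalences. Note that $L$ does not depend on $g$.

\medskip\noindent
{\sl Step 6: $L$ acts properly and cocompactly.}
Consider the fibre bundle
\begin{equation}
\Gamma\bs G_2\longrightarrow\Gamma_0\bs(\hG/R).
\end{equation}
Its base is a closed connected manifold. Its fibre $\Delta\bs(G\cap R)$ contains the closed connected manifold $\Delta\bs E$, and the inclusion is a homotopy equivalence. By the Serre spectral sequence, the highest degree in which $H^*(\Gamma\bs G_2;\ZZ_2)$ is non-zero is $\dim\s+\dim E=\dim L$. Comparing with Step 1, we get $\dim L=m'$ and $\deg\tau=\dim E$.

Suppose that $\tau$ vanishes on $\ee$. Then $\tau$ is exact on the fibre, so $\tau=d\alpha$ over a small ball $O$ in the base. The form $\sigma$ is cohomologous to the pull-back $\sigma_O$ of a top-degree form with compact support in $O$. Then $\sigma_O\wedge\tau=\pm d(\sigma_O\wedge\alpha)$ on all of $\Gamma\bs G_2$, contrary to (\ref{nonexact2}).

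So $\tau$ restricts to a volume form on $\ee$, and $\sigma\wedge\tau$ restricts to a volume form on $\l$. On a unimodular Lie algebra there is no non-zero exact form of top degree. By (\ref{factor}), $\nu$ too restricts to a volume form on $\l$. In other words,
\begin{equation}
\g_1=\l\oplus{\rm Ad}(g)\b\qquad\hbox{for every $g\in G$.}
\label{transverse}
\end{equation}

By (\ref{transverse}), every orbit of $L$ is open in the fibre of (\ref{sub}) that contains it. The fibres are connected, so they are the orbits of $L$, and each orbit map $L\to G_1/B_g$ is a covering. This map is the composition of the homotopy equivalences $L\to G_1$ and $G_1\to G_1/B_g$. It is therefore a diffeomorphism.

Local sections of (\ref{sub}) now exhibit $G/B$ as a principal $L$-bundle over the compact manifold $G_1\bs G$. By Step 1, $L$ satisfies (a). It contains $S$, whose non-compact factors are those of a Levi subgroup of $G$.

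\medskip\noindent
{\sl Step 7: $L$ has a uniform lattice.}
Steps 5 and 6 hold for every choice of $S$, and we now make a particular one. Let $\Gamma_S\subset S$ be the inverse image of $\Gamma_0$, which is a uniform lattice. It is enough to arrange that a subgroup $\Gamma_1$ of finite index in $\Gamma_S$ normalizes $\Delta$. For we may then take $\Gamma_1$ torsion-free, so that it meets $E$ trivially. The group $\Gamma_1\Delta$ then meets $E$ in a uniform lattice and projects onto a uniform lattice of $L/E$. So it is a uniform lattice in $L$.

Choose generators $\delta_1,\dots,\delta_k$ of $\Delta$. Because $\Delta\subset D$, the group $\hG$ acts algebraically, by simultaneous conjugation, on
\begin{equation}
{\cal Y}=N\delta_1\times\dots\times N\delta_k.
\end{equation}
Malcev coordinates on $N$ adapted to $\Lambda$ \cite[Section 5.1]{CG} identify the variety ${\cal Y}$ with $\RR^r$. They identify its $\Gamma$-invariant subset $\Lambda\delta_1\times\dots\times\Lambda\delta_k$ with $\ZZ^r$.

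Let ${\cal P}$ be the span of the $\Gamma$-translates of the coordinate functions. Since the action is algebraic, ${\cal P}$ is a finite-dimensional space of polynomials. By Zariski density it carries a representation $\rho$ of $\hG$. The elements of ${\cal P}$ that take integer values on $\ZZ^r$ form a $\Gamma$-invariant lattice ${\cal P}_\ZZ$. If $\rho(h)$ preserves ${\cal P}_\ZZ$, then $h$ and $h^{-1}$ preserve $\ZZ^r$. They then conjugate each $\delta_i$ into $\Lambda\delta_i$, so $h$ normalizes $\Delta$.

Give ${\cal P}$ the integral structure ${\cal P}_\ZZ$. The Zariski closure ${\cal J}$ of $\rho(\Gamma)$ is Zariski connected and defined over $\QQ$. So it has a maximal connected semisimple subgroup ${\cal S}$ defined over $\QQ$ \cite[Theorem 2.3]{PR}. Levi subgroups are conjugate, so we can choose $S$ with $\rho(S)={\cal S}(\RR)^0$.

Let $\pi$ be the projection of ${\cal J}$ onto its quotient by the radical. Its restriction to ${\cal S}$ is onto and has finite kernel. A surjective $\QQ$-homomorphism maps arithmetic subgroups to arithmetic subgroups \cite[Theorem 4.1]{PR}. So $\pi({\cal S}(\ZZ))$ has finite index in $\pi({\cal J}(\ZZ))$. Also
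\begin{equation}
\pi\rho(\Gamma_S)=\pi\rho(\Gamma)\subset\pi({\cal J}(\ZZ)).
\end{equation}
As $\rho(\Gamma_S)\subset{\cal S}$, some subgroup $\Gamma_1$ of finite index in $\Gamma_S$ satisfies $\rho(\Gamma_1)\subset{\cal S}(\ZZ)$. This subgroup normalizes $\Delta$. We have proved (b), and with it (ii).

\medskip\noindent
{\sl Step 8: proof of (iii).}
Starkov \cite{Starkov} has shown that a lattice in a connected semisimple Lie group has vanishing first cohomology in every finite-dimensional real representation, provided the group has no quotient locally isomorphic to $SO(1,d)$ or $SU(1,d)$. This applies to $\Gamma_0$. So all finite-dimensional representations of $\Gamma_0$ are completely reducible, and its abelianization is finite.

Take the quotient of the Zariski closure of $\Gamma$ by $N$, and then by the centre of that quotient. In the resulting linear algebraic group the image of $\Gamma$ is Zariski dense. It is a homomorphic image of $\Gamma_0$, since $\Delta\subset D$. The algebraic group is therefore reductive and has no torus quotient, so it is semisimple. This means that $D=R$.

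It follows that $[\hG,\hG]\subset SN\subset L$. So $\hG/L$ is a contractible abelian Lie group, that is, a vector group. The homomorphism $\Gamma\to\hG/L$ factors through $\Gamma_0$ and must be trivial. Thus $\Gamma\subset L$. \qed
\bigskip

A few words on the hypotheses are in order. Some condition like admissibility is needed, since Maeta \cite{Maeta} has shown that the analogue of Kobayashi's conjecture can fail for general solvable groups. The volume form is needed for (i) and (ii). To see this, take $G=SO_0(2,2d)$, and let $K$ be a maximal connected triangular subgroup of $SO_0(1,2d)$. Torsion-free uniform lattices of $U(1,d)$ give compact quotients of $G/K$ \cite{Kulkarni}, and they are not lattices in $G$.

Any algebraic isotropy group can be traded in this way for a cocompact triangular subgroup. A criterion that dispensed with the volume form would therefore settle the existence problem for reductive spaces as well. The theorem does not do this. It says nothing about non-amenable $K$, and there it does not supersede the obstructions of \cite{Torre,Morita,KMT}.

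The following examples show how the criterion is used.

\bigskip\noindent
{\sl Example 1: $K$ compact, or $G$ semisimple}
\medskip

For compact $K$, conditions (a) and (b) just say that $G$ has a uniform lattice. Then $G$ is unimodular, which in dimension three is the restriction to Bianchi class A. If instead $G$ is semisimple, the group $L$ in (ii) is cocompact in $G$, and it can act properly only if $K$ is compact. By Borel's existence theorem for uniform lattices \cite{Borel}, $G/K$ then has a compact quotient exactly when $K$ is compact. Special cases of this are contained in \cite{BL,Morita}.

\bigskip\noindent
{\sl Example 2: $M$ contractible}
\medskip

Here $K$ is connected and contains a maximal compact subgroup of $G$. Hence $K_1=K$ and $G=G_1K$. Step 6 gives $G_1=LB$, so $G=LK$. Thus $L$ acts transitively on $M$ with compact isotropy, and it preserves a Riemannian metric. A contractible space satisfying the hypotheses of the theorem therefore has a compact quotient if and only if some subgroup of $G$ makes it a homogeneous Riemannian geometry with a compact quotient.

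\bigskip\noindent
{\sl Example 3: The Poincar\'e group}
\medskip

Let $G$ be the semidirect product of a connected linear semisimple group $S$, without compact factors, and a finite-dimensional $S$-module $V$. Let $K$ be amenable, with $G/K$ carrying an invariant volume form. By (ii) we may take $L=SW$ for a submodule $W\subset V$. Now $L$ acts properly and cocompactly on $G/K$ if and only if $K$ does so on the affine space $G/L=V/W$. So {\it $G/K$ has a compact quotient if and only if, for some submodule $W$, the group $K$ acts properly and cocompactly on $V/W$ and $SW$ has a uniform lattice.}

For the Poincar\'e group we have $S=SO_0(1,d)$ and $V=\RR^{1,d}$, with $d\geq2$. The only submodules are $0$ and $V$. The group $S$ always has a uniform lattice.

Suppose that $G$ has one, $\Gamma$. By (i), $p(\Gamma)$ is a uniform lattice in $S$, and so $\Gamma\cap V$ is a lattice in $V$. The quadratic forms invariant under $p(\Gamma)$ are the multiples of the Minkowski form, so one non-zero multiple $q$ is rational on $\Gamma\cap V$. Then $SO(q,\ZZ)$ is cocompact, so $q$ does not represent zero \cite[Theorem 4.12]{PR}. By Meyer's theorem $d\leq3$. Conversely, the forms $x^2+y^2-3t^2$ and $x^2+y^2+z^2-7t^2$ give uniform lattices for $d=2$ and $d=3$.

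Thus $G/K$ has a compact quotient in exactly two cases: $K$ acts properly and cocompactly on Minkowski space, or $K$ is compact and $d\leq3$.

\bigskip\noindent
{\sl Example 4: A space that passes the cohomological tests}
\medskip

In Example 3 take $S=Sp(2n,\RR)$ and $V=\RR^{2n}$. Let $K\subset V$ be a symplectic subspace of dimension $2k$, where $0<k<n$. The symplectic form defines a closed left-invariant 2-form $\Omega$ on $G$. If $\nu$ is the pull-back of the volume form of $G/K$, then $\nu\wedge\Omega^k$ is a non-zero form of top degree on the unimodular algebra $\g$. So $\nu$ is non-zero even in $H^m(\g)$, and the conditions of Torre and Morita both hold. But $V$ is irreducible, and $K$ is neither compact nor cocompact in $V$. Hence $G/K$ has no compact quotient.

\bigskip\noindent
{\sl Example 5: Non-standard quotients}
\medskip

Let $G=SL(2,\RR)\times\RR$ and $K=\{(a_t,t)\}$, where $a_t={\rm diag}(e^t,e^{-t})$. Then $M$ is three-dimensional anti-de Sitter space. Let $\Gamma_0\subset SL(2,\RR)$ be a torsion-free uniform lattice, and let $\Gamma$ be the graph of a non-zero homomorphism $\Gamma_0\to\RR$. If the homomorphism is small, $\Gamma\bs M$ is one of Goldman's compact Lorentzian space forms \cite{Goldman}. The only closed connected subgroup that contains a subgroup of finite index in $\Gamma$ is $G$ itself, which does not act properly. So the hypothesis in (iii) cannot be omitted. The proof produces $L=SL(2,\RR)$, with the undeformed lattice $\Gamma_0$.

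This example also shows that the isotropy group of a space with a compact quotient can have an unbounded image in $\bar S$.

\end{document}
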